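\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\bS{\mathbb{S}}
\def\bH{\mathbb{H}}
\def\cY{\mathcal{Y}}
\def\cL{\mathcal{L}}
\def\Vol{\operatorname{Vol}}

\begin{document}
\title{Monotonicity in the order and positive mass\\ for fractional Yamabe problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how the fractional Yamabe constants of the conformal infinity of a Poincar\'e--Einstein manifold depend on the order $2\gamma$. For conformal infinities of nonnegative Yamabe type, we prove that the normalized constants decrease on the whole interval $0<\gamma\leq 1$, strictly unless the manifold is hyperbolic space. As $\gamma\to0^+$ they converge, at a universal quadratic rate, to the optimal constant in a logarithmic Sobolev inequality. A first order expansion at $\gamma=1$ shows that the monotonicity fails on $[1,2]$. We also prove the positivity of the fractional mass conjectured by Kim, Musso, and Wei. The proofs rest on an exact formula for the change of the total curvature with the order, a sharp gradient bound, and comparison with radial solutions on hyperbolic space.
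\end{abstract}

\noindent{\bf 2020 MSC} 53C18, 53C25, 35R11, 58J50.

{\small\noindent{\bf Keywords:} fractional Yamabe constant, expansion in the order, logarithmic Sobolev inequality, Poincar\'e--Einstein manifold, positive mass.}

\section{Introduction}

The fractional Laplacian has a conformally covariant counterpart on the boundary at infinity $M^n$ of any Poincar\'e--Einstein manifold $(X^{n+1},g_+)$. For each metric $g$ in the conformal class induced on $M$, scattering theory produces operators $P^g_\gamma$ with the principal symbol of $(-\Delta_g)^\gamma$, see \cite{GZ,CG}. The case $\gamma=1$ is the conformal Laplacian and the case $\gamma=2$ is the Paneitz operator. For noninteger $\gamma$ the operator is nonlocal and carries information about the interior of $X$. The associated Sobolev constants are the \emph{fractional Yamabe constants} of Gonz\'alez and Qing \cite{GoQ},
\begin{align*}
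Y_\gamma(M):=\inf_{g}\ \Vol(M,g)^{-\frac{n-2\gamma}{n}}\int_M P^g_\gamma1\ dv_g,\qquad 0<\gamma<\tfrac n2,
\end{align*}
where $g$ runs through the conformal class. To compare different orders, set
\begin{align*}
\cY(\gamma):=\left(\frac{\max\{Y_\gamma(M),0\}}{Y_\gamma(\bS^n)}\right)^{1/\gamma}.
\end{align*}
Inequalities between the values of $\cY$ are known for some special pairs of orders \cite{CLW,WZ1,Z}. They have been put forward in \cite{Z} as evidence for a positive answer to the question
\begin{align}\label{q}
\text{\emph{Is $\cY(\gamma)$ a nonincreasing function of $\gamma$?}}
\end{align}

We extend $\cY$ to $\gamma=0$ with an idea from the work of Hern\'andez-Santamar\'ia and Salda\~na \cite{HS} on the small order limit of fractional Lane--Emden problems. There, a function is kept fixed and its Sobolev deficit is expanded in the order. The first order term involves the logarithmic Laplacian of \cite{CW} and gives a logarithmic Sobolev inequality. In our setting, the same expansion leads to the operator $\cL_g:=\partial_\gamma P^g_\gamma|_{\gamma=0}$, which has been studied on the sphere in \cite{FS}. We define $\cY(0)$ as the largest number such that
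\begin{align}\label{logsob}
\frac2n\int_M f^2\ln(f^2)\,dv_g\leq\int_M f\cL_gf\,dv_g+a_n-\ln\cY(0)
\end{align}
for all positive $f\in C^\infty(M)$ with $\int_Mf^2dv_g=1$. Here $a_n:=-2\frac{\Gamma'}{\Gamma}(\frac n2)-\frac2n\ln|\bS^n|$ is the constant in the Euclidean inequality used in \cite{HS}.

Our first result answers \eqref{q} for all orders up to that of the conformal Laplacian. Precise definitions are given in Section \ref{sec:def}.

\begin{theorem}\label{thm:mon}
Let $n\geq3$ and let $(X^{n+1},g_+)$ be a Poincar\'e--Einstein manifold with $Y_1(M)\geq0$. If $X$ is the hyperbolic space $\bH^{n+1}$, then $\cY\equiv1$ on $[0,1]$. Otherwise,
\begin{align*}
\cY(\gamma)<\cY(\sigma)\qquad\text{for all }0\leq\sigma<\gamma\leq1.
\end{align*}
Moreover, there is $C>0$ depending only on $n$ such that
\begin{align}\label{rate}
\cY(\sigma)\leq\cY(0)\leq e^{C\sigma^2}\cY(\sigma)\qquad\text{for all }\sigma\in(0,\tfrac14].
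\end{align}
\end{theorem}

For higher orders the answer is negative.

\begin{theorem}\label{thm:counter}
For every odd $n\geq5$ there are a Poincar\'e--Einstein manifold $(X^{n+1},g_+)$ with $Y_1(M)>0$ and a number $\varepsilon>0$ such that
\begin{align*}
\cY(\gamma)<\cY(1)=\cY(2)\qquad\text{for all }\gamma\in(1,1+\varepsilon).
\end{align*}
\end{theorem}

The main difficulty is that operators of different orders come from different equations in $X$. We fix a metric whose curvature of order $2\sigma$ equals that of the round sphere, and we write the corresponding solution in $X$ as a radial hyperbolic solution composed with a function $z$. We then prove the sharp bound $|\nabla z|^2\leq z^2-1$ (Proposition \ref{prop:grad}). The change of the normalized total curvature between the orders $2\sigma$ and $2\gamma$ turns out to be $\sigma^2-\gamma^2$ times a positive weighted integral of the defect in this bound (Proposition \ref{prop:id}). This gives the monotonicity. Expanding the same formula to first order at $\gamma=0$ gives \eqref{rate}, and expanding it at $\gamma=1$ gives Theorem \ref{thm:counter}.

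Composing a singular radial solution with the distance function, we also obtain a positive mass theorem. This part concerns a fixed order and needs no expansion in $\gamma$. We write $\lambda_0(X)$ for the bottom of the spectrum of $-\Delta_{g_+}$.

\begin{theorem}\label{thm:mass}
Let $n\geq2$, $\gamma\in(0,1)$, and let $(X^{n+1},g_+)$ be a Poincar\'e--Einstein manifold with $\lambda_0(X)>\frac{n^2}4-\gamma^2$ and $Y_\gamma(M)>0$. Let $g$ be a metric in the conformal class which is flat near $p\in M$, let $x$ be Euclidean coordinates centered at $p$, and let $G$ be the Green function of $P_\gamma^g$. If $X$ is not $\bH^{n+1}$, then
\begin{align*}
\liminf_{x\to0}\left(G(p,x)-c_{n,\gamma}|x|^{2\gamma-n}\right)>0,\qquad c_{n,\gamma}:=\frac{\Gamma(\frac n2-\gamma)}{4^\gamma\pi^{n/2}\Gamma(\gamma)}.
\end{align*}
\end{theorem}

Such a metric $g$ exists for every $p$ if $n=2$ or if $M$ is locally conformally flat. In these two cases, Kim, Musso, and Wei \cite{KMW} conjectured that the constant term in the expansion of $G$ is positive unless $X$ is hyperbolic space, and they used this as a hypothesis to solve the fractional Yamabe problem. Mayer and Ndiaye \cite{MN} obtained solutions by a topological argument which avoids the sign of the mass.

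Let us describe the earlier work on \eqref{q}. Guillarmou and Qing \cite{GuQ} showed that $Y_1>0$ implies the positivity of $P_\gamma$ for $\gamma\in(0,1)$. Chen, Lai, and Wang \cite{CLW} proved a sharp inequality which amounts to $\cY(1)\leq\cY(\frac12)$. Under positivity assumptions, Wang and Zhou \cite{WZ1} compared the parameters $\gamma$ and $\gamma+1$ for $\gamma\in(0,1)$, and Zhou \cite{Z} compared $\frac12$ with $\gamma\in(\frac12,1)$ and $1$ with $\gamma\in(1,2)$, including the equality cases. The last comparison contains the inequality $\cY(\gamma)<\cY(1)$ in Theorem \ref{thm:counter}. We prove this inequality independently, and the new point in that theorem is that $\cY$ returns to the value $\cY(1)$. We are not aware of an earlier comparison between two arbitrary orders in $(0,1)$, or between any two orders below $\frac12$. In another direction, Wang and Zhou \cite{WZ2} bounded $\cY(\gamma)$ by the relative volume of $X$, extending \cite{DJ,LQS}.

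Several of our tools have well-known origins. Maximum principles for the gradient of an eigenfunction on $X$ go back to Lee \cite{L} and Qing \cite{Q}, and were developed for fractional orders by Case and Chang \cite{CC}. Gradient comparison with one-dimensional models is due to Kr\"oger \cite{Kr} and Bakry and Qian \cite{BQ}. The proof of Theorem \ref{thm:mass} is a version of the Cheeger--Yau comparison \cite{CY} with a Neumann condition at infinity, and it uses the distance function near $M$ in the spirit of \cite{DJ,LQS,WZ2}.

Section \ref{sec:def} fixes the notation and lists the results that we quote. Section \ref{sec:aux} treats the radial solutions and the expansion at $\gamma=0$, and Section \ref{sec:grad} contains the gradient bound. Theorem \ref{thm:mass} is proved in Section \ref{sec:mass}, and Theorems \ref{thm:mon} and \ref{thm:counter} in Section \ref{sec:order}. We end with some comments in Section \ref{sec:rmk}.

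\section{Definitions and notation}\label{sec:def}

Let $X$ be the interior of a compact connected manifold $\overline X$ of dimension $n+1$ with boundary $M$. We call $(X,g_+)$ \emph{Poincar\'e--Einstein} if $\operatorname{Ric}_{g_+}=-ng_+$ and $r^2g_+$ extends to a smooth metric on $\overline X$ for a boundary defining function $r$. The restrictions of these metrics to $M$ form a conformal class, and $g$ always denotes an element of it. The manifold $X$ is complete, with bounded curvature and positive injectivity radius. The symbols $\nabla$, $\Delta$, and integrals over $X$ refer to $g_+$.

For each $g$ there is a defining function $r$ such that, in a collar of $M$,
\begin{align}\label{collar}
g_+=r^{-2}(dr^2+g_r),\qquad g_r=g+O(r^2).
\end{align}
On an open set where $g$ is flat, one has $g_r=g+O(r^n)$, see \cite{FG}. We write $e=O_1(r^2)$ if $|e|+|r\partial_re|\leq Cr^2$. For $\gamma\in(0,\frac n2)$, let
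\begin{align*}
h=h_\gamma:=\tfrac n2-\gamma,\qquad\lambda_\gamma:=h(n-h)=\tfrac{n^2}4-\gamma^2,\qquad D_\gamma:=-\Delta-\lambda_\gamma,\qquad d_\gamma:=4^\gamma\frac{\Gamma(\gamma)}{\Gamma(-\gamma)}.
\end{align*}
Note that $d_\gamma<0$ for $\gamma\in(0,1)$, that $d_\gamma\to-1$ as $\gamma\to0$, and that $|d_\gamma|/(1-\gamma)\to4$ as $\gamma\to1^-$. We use the following known facts.

\begin{enumerate}
\item[(F1)] (\cite{GZ}, see also \cite{CG}) Let $\gamma\in(0,1)$ and $\lambda_0(X)>\lambda_\gamma$. Every $f\in C^\infty(M)$ has a unique \emph{extension} $u\in C^\infty(X)$ with $D_\gamma u=0$ and
\begin{align}\label{ext}
u=r^h\left(f+d_\gamma^{-1}(P^g_\gamma f)\,r^{2\gamma}+O_1(r^2)\right).
\end{align}
The derivatives of $r^{-h}u$ along $M$ are bounded. The operator $P^g_\gamma$ is a self-adjoint elliptic pseudodifferential operator, and $P_\gamma^{e^{2\omega}g}f=e^{-(n-h)\omega}P^g_\gamma(e^{h\omega}f)$.

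If $\lambda_0(X)=\frac{n^2}4$, then $P^g_\gamma f$ continues analytically to $\gamma\in[0,\frac n2)$ and $(P^g_0)^2=\mathrm{Id}$. The extension continues analytically, as a function on $X$, to $\gamma\in(0,\frac n2)$, and still satisfies $r^{-h}u\to f$. For integer $\gamma\geq 1$, $P_\gamma^g$ is a differential operator determined locally by $g$.

\item[(F2)] (\cite{GoQ}, see also \cite{KMW}) Let $\gamma\in(0,1)$ and $\lambda_0(X)>\lambda_\gamma$. The first eigenvalue of $P^g_\gamma$ has a positive eigenfunction and has the sign of $Y_\gamma(M)$. If it is positive, then $(P^g_\gamma)^{-1}$ preserves nonnegativity. If $0<Y_\gamma(M)<Y_\gamma(\bS^n)$, then $Y_\gamma(M)$ is attained by a smooth metric $g$, and $P^g_\gamma1$ is constant.

\item[(F3)] (\cite{L,Q}) Let $n\geq3$. There is a positive function $V=r^{-1}(1+O_1(r^2))$ with $\Delta V=(n+1)V$. The function $V^2-|\nabla V|^2$ is superharmonic and has boundary values $\frac{R_g}{n(n-1)}$, where $R_g$ is the scalar curvature. If $Y_1(M)\geq0$, then $\lambda_0(X)=\frac{n^2}4$.

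\item[(F4)] (\cite{WZ2}) If $n\geq3$, $Y_1(M)\geq0$, and $\gamma\in(0,1)$, then $\cY(\gamma)^{n/2}$ is at most the volume of any geodesic ball in $X$ divided by that of a hyperbolic ball of the same radius. By the Bishop--Gromov theorem, $\cY(\gamma)<1$ unless $X=\bH^{n+1}$.
\end{enumerate}

If $f>0$, then its extension is positive. Indeed, its negative part has compact support, so it vanishes because $\lambda_0(X)>\lambda_\gamma$, and the strong maximum principle applies. By linearity, $f\geq0$ has a nonnegative extension. We denote the extension of $f=1$ by $u_\gamma$.

On the round sphere, $P_\gamma1=\Lambda_\gamma:=\Gamma(\frac n2+\gamma)/\Gamma(\frac n2-\gamma)$ and $Y_\gamma(\bS^n)=\Lambda_\gamma|\bS^n|^{2\gamma/n}$, see \cite{B}. We set
\begin{align*}
q_\gamma:=\frac{P^g_\gamma1}{\Lambda_\gamma},\qquad\bar q_\gamma:=\frac1{\Vol(M,g)}\int_Mq_\gamma\,dv_g,\qquad\cY_\gamma(g):=\max\{\bar q_\gamma,0\}^{1/\gamma}\left(\frac{\Vol(M,g)}{|\bS^n|}\right)^{2/n},
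\end{align*}
so that $\cY(\gamma)=\inf_g\cY_\gamma(g)$. For $\gamma\in(0,1)$ we also put $S_\gamma:=\Lambda_\gamma/d_\gamma<0$. Then
\begin{align}\label{uexp}
u_\gamma=r^h\left(1+q_\gamma S_\gamma r^{2\gamma}+O_1(r^2)\right).
\end{align}

\section{Auxiliary results}\label{sec:aux}

\subsection{Radial solutions and their dependence on the order}

On $\bH^{n+1}$, let $t$ be the distance to a point and let $z=\cosh t$. A function $\varphi(z)$ is annihilated by $D_\gamma$ if and only if
\begin{align}\label{ode}
(z^2-1)\varphi''+(n+1)z\varphi'+\lambda_\gamma\varphi=0.
\end{align}
For $\gamma\in(0,\frac n2)$, let $\varphi_\gamma$ be the solution which is smooth at $z=1$ and satisfies $z^h\varphi_\gamma(z)\to1$ as $z\to\infty$. It equals $\varphi_\gamma(1)$ times the mean of $(z+\omega_1\sqrt{z^2-1})^{-h}$ over $\omega\in\bS^n$. Letting $z\to\infty$ and evaluating a beta integral, we find
\begin{align}\label{phi1}
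\varphi_\gamma(1)=\frac{|\bS^n|\,\Gamma(\frac n2+\gamma)}{2^{\gamma+n/2}\pi^{n/2}\Gamma(\gamma)}.
\end{align}
The round metric corresponds to $r=2e^{-t}$, that is, to $z=\frac1r+\frac r4$, and for this metric $u_\gamma=\varphi_\gamma(z)$. Hence
\begin{align}\label{phiexp}
\varphi_\gamma(z)=z^{-h}\left(1+S_\gamma z^{-2\gamma}+O(z^{-2})\right)\qquad\text{for }\gamma\in(0,1).
\end{align}
This expansion comes from convergent series at $z=\infty$ and can be differentiated.

\begin{lemma}\label{lem:k}
Let $\gamma\in(0,\frac n2)$. Then $\varphi_\gamma>0$ and $\varphi_\gamma'<0$ on $[1,\infty)$, and $k(z):=-\sqrt{z^2-1}\,\varphi_\gamma'(z)/\varphi_\gamma(z)$ is an increasing homeomorphism of $[1,\infty)$ onto $[0,h)$.
\end{lemma}
\begin{proof}
Positivity follows from the integral representation, and \eqref{ode} gives
\begin{align}\label{dphi1}
\varphi_\gamma'(1)=-\frac{\lambda_\gamma}{n+1}\varphi_\gamma(1)<0.
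\end{align}
As a function of $t$, $k$ solves $\dot k=k^2-nk\coth t+\lambda_\gamma$ with $k(0)=0$ and $\dot k(0)>0$. The right-hand side is positive when $k=0$ and negative when $k=h$, so $0<k<h$ for $t>0$. At a first zero of $\dot k$ we would have $\ddot k=nk/\sinh^2t>0$, which is impossible. Thus $k$ increases to a root of $k^2-nk+\lambda_\gamma$, and this root must be $h$.
\end{proof}

The function $z$ solves \eqref{ode} for the parameter $\frac n2+1$, so we set $\varphi_{n/2+1}(z):=z$. Let $A_\gamma:=\varphi_\gamma''/\varphi_\gamma'$ and
\begin{align*}
K_{\gamma,\sigma}(z):=\frac{1}{|\varphi_\sigma'(z)|(z^2-1)^{\frac{n+3}2}}\int_1^z|\varphi_\gamma'(\zeta)\varphi_\sigma'(\zeta)|(\zeta^2-1)^{\frac{n+1}2}\,d\zeta.
\end{align*}
This function extends to a positive continuous function on $[1,\infty)$.

\begin{lemma}\label{lem:order}
Let $\gamma\in(0,\frac n2)$ and $\sigma\in(0,\frac n2)\cup\{\frac n2+1\}$. Then
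\begin{align}\label{wr}
|\varphi_\gamma'|\,(A_\sigma-A_\gamma)=(\sigma^2-\gamma^2)K_{\gamma,\sigma}.
\end{align}
Moreover, there is $C=C(n)$ such that
\begin{align}\label{Kbd}
\varphi_\gamma K_{\gamma,\sigma}\leq C\gamma^2\,\varphi_{1/2}K_{1/2,\sigma}\qquad\text{for }\gamma\in(0,\tfrac12].
\end{align}
\end{lemma}
\begin{proof}
Differentiating \eqref{ode}, we obtain
\begin{align*}
\left((z^2-1)^{\frac{n+3}2}\varphi_\gamma''\right)'=-(\lambda_\gamma+n+1)(z^2-1)^{\frac{n+1}2}\varphi_\gamma'.
\end{align*}
Therefore the function $(z^2-1)^{\frac{n+3}2}\varphi_\gamma'\varphi_\sigma'(A_\sigma-A_\gamma)$, which vanishes at $z=1$, has derivative $(\sigma^2-\gamma^2)(z^2-1)^{\frac{n+1}2}\varphi_\gamma'\varphi_\sigma'$. This proves \eqref{wr}. In particular $A_\gamma$ increases with $\gamma$, and so does $\varphi_\gamma'(z)/\varphi_\gamma'(1)$. The same Wronskian argument applied to \eqref{ode} itself shows that $\varphi_\gamma(z)/\varphi_\gamma(1)$ increases with $\gamma$. By \eqref{dphi1}, it follows that $\varphi_\gamma K_{\gamma,\sigma}/(\lambda_\gamma\varphi_\gamma(1)^2)$ increases with $\gamma$. Since $\varphi_\gamma(1)\leq C\gamma$ on $(0,\frac12]$ by \eqref{phi1}, we get \eqref{Kbd}.
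\end{proof}

\subsection{A Green identity and the expansion at order zero}

\begin{lemma}\label{lem:green}
Let $\gamma\in(0,1)$, $\lambda_0(X)>\lambda_\gamma$, and $\beta\in\R$. Let $v\in C^\infty(X)$ satisfy $v=r^h(1+\beta r^{2\gamma}+O_1(r^2))$. If $D_\gamma v\geq0$, then $v\geq u_\gamma$, and if $D_\gamma v\leq0$, then $v\leq u_\gamma$. In both cases,
\begin{align*}
\int_Xu_\gamma D_\gamma v=2\gamma\int_M(\beta-q_\gamma S_\gamma)\,dv_g.
\end{align*}
\end{lemma}
\begin{proof}
We have $-\operatorname{div}(u_\gamma^2\nabla(v/u_\gamma))=u_\gamma D_\gamma v$, and $v/u_\gamma\to1$ at $M$. The inequalities follow from the maximum principle. Integrating over the complement of the collar $\{r<\varepsilon\}$, we obtain the boundary term
\begin{align*}
\int_{\{r=\varepsilon\}}(u_\gamma\,r\partial_rv-v\,r\partial_ru_\gamma)\,\varepsilon^{-n}dv_{g_\varepsilon}=2\gamma\int_M(\beta-q_\gamma S_\gamma)\,dv_g+O(\varepsilon^{2-2\gamma}),
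\end{align*}
by \eqref{uexp}. We conclude by monotone convergence.
\end{proof}

\begin{lemma}\label{lem:zero}
Let $n\geq3$ and $Y_1(M)\geq0$. Then $Y_\gamma(M)>0$ for all $\gamma\in(0,1)$. For every $g$ the limit $\cY_0(g):=\lim_{\gamma\to0^+}\cY_\gamma(g)$ exists, and $\cY(0)=\inf_g\cY_0(g)$.
\end{lemma}
\begin{proof}
For the positivity we use the barrier of \cite{GuQ}. Choose $g$ with $R_g\geq0$. By (F3), the function $V^2-|\nabla V|^2$ is nonnegative, and it is positive at a minimum point of $V$. Since
\begin{align*}
D_\gamma V^{-h}=h(h+1)V^{-h-2}(V^2-|\nabla V|^2),
\end{align*}
Lemma \ref{lem:green} with $\beta=0$ gives $q_\gamma\geq0$ and $\bar q_\gamma>0$. Pairing $P_\gamma^g1$ with the positive eigenfunction in (F2), we see that $P^g_\gamma$ is a positive operator and $Y_\gamma(M)>0$.

Now let $g$ be arbitrary. Letting $\gamma\to0^+$, we find that $P^g_0$ is nonnegative. Since $(P^g_0)^2=\mathrm{Id}$, it is the identity. Let $\hat g=f^{4/n}g$ with $f>0$ and $\int_Mf^2dv_g=1$. By conformal covariance,
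\begin{align*}
\int_MP_\gamma^{\hat g}1\,dv_{\hat g}=\int_Mf^{1-\frac{2\gamma}n}P^g_\gamma f^{1-\frac{2\gamma}n}\,dv_g=1+\gamma\int_M\Big(f\cL_gf-\frac2nf^2\ln(f^2)\Big)dv_g+o(\gamma).
\end{align*}
Moreover, $\Lambda_\gamma=1+2\gamma\frac{\Gamma'}{\Gamma}(\frac n2)+o(\gamma)$. Therefore
\begin{align*}
\ln\cY_0(\hat g)=\int_M\Big(f\cL_gf-\frac2nf^2\ln(f^2)\Big)dv_g+a_n.
\end{align*}
Since $\cY_\gamma(\hat g)$ is invariant under constant rescaling of $\hat g$, the claim follows from \eqref{logsob}.
\end{proof}

\subsection{A Bochner formula}

\begin{lemma}\label{lem:bochner}
Let $\kappa\in\{0,1\}$, $z,a\in C^\infty(X)$, and $W:=z^2-\kappa-|\nabla z|^2$. Assume that
\begin{align}\label{zeq}
\Delta z=(n+1)z+aW
\end{align}
and that $W\geq0$. Then either $W>0$ in $X$ or $W\equiv0$. In the second case, if $z$ has a positive minimum, then $X=\bH^{n+1}$.
\end{lemma}
\begin{proof}
Bochner's formula, the Einstein equation, and \eqref{zeq} give
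\begin{align*}
\tfrac12\Delta W&=z\Delta z+(n+1)|\nabla z|^2-|\nabla^2z|^2-\langle\nabla z,\nabla\Delta z\rangle\\
&=-|\nabla^2z-zg_+|^2-azW-\langle\nabla z,\nabla(aW)\rangle.
\end{align*}
Thus $W$ is a nonnegative supersolution of a linear elliptic equation with smooth coefficients, and the alternative follows from the strong maximum principle. If $W\equiv0$, then $\nabla^2z=zg_+$. A complete manifold with a nontrivial solution of this equation that has a critical point is hyperbolic space, see \cite{Ka}.
\end{proof}

Equation \eqref{zeq} arises as follows. Suppose that $D_\sigma u=0$ and $u=\Phi(z)$, where $\Phi'\neq0$ and
\begin{align}\label{odek}
(z^2-\kappa)\Phi''+(n+1)z\Phi'+\lambda_\sigma\Phi=0.
\end{align}
Then the chain rule shows that \eqref{zeq} holds with $a=\Phi''(z)/\Phi'(z)$.

\section{Gradient bounds for metrics of positive fractional curvature}\label{sec:grad}

In this section $\sigma\in(0,1)$, $\lambda_0(X)>\lambda_\sigma$, $h=h_\sigma$, and $u=u_\sigma$. The derivatives along $M$ contribute $O(r^2)$ to $|\nabla\ln u|^2$. Hence, by \eqref{uexp},
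\begin{align}\label{bdry}
h-\frac{|\nabla u|}{u}=2\sigma|S_\sigma|\,q_\sigma r^{2\sigma}+o(r^{2\sigma})\qquad\text{uniformly as }r\to0.
\end{align}
We first compare $u$ with the solutions of \eqref{odek} for $\kappa=0$.

\begin{lemma}\label{lem:horo}
If $q_\sigma>0$ on $M$, then $|\nabla u|<hu$ in $X$.
\end{lemma}
\begin{proof}
By \eqref{bdry}, the inequality holds near $M$, so $U:=\{|\nabla u|>hu\}$ is relatively compact in $X$. Suppose that $U\neq\emptyset$. Define continuous functions $\zeta>0$ and $I$ on $U$ by
\begin{align*}
|\nabla u|=hu+2\sigma\zeta^{h-n},\qquad u=I\zeta^{-h}+\zeta^{h-n}.
\end{align*}
At $\partial U$ we have $\zeta\to\infty$, and hence $I\to\infty$. Thus $I$ attains its minimum $I_0\in\R$ at some point $x_0\in U$.

The function $\Phi(z):=I_0z^{-h}+z^{h-n}$ solves \eqref{odek} with $\kappa=0$ and satisfies
\begin{align*}
-z\Phi'(z)=h\Phi(z)+2\sigma z^{h-n}.
\end{align*}
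It follows that $\{\Phi>0\}$ is an interval $(0,z_0)$ with $z_0\leq\infty$, and that $\Phi$ is a decreasing diffeomorphism of this interval onto $(0,\infty)$. Let $z:=\Phi^{-1}(u)\in C^\infty(X)$.

In $U$ we have $\Phi(\zeta)\leq u$, so $z\leq\zeta$, with equality at $x_0$. Therefore $|\nabla u|\leq-z\Phi'(z)$ in $U$, with equality at $x_0$. Outside $U$ we have $|\nabla u|\leq hu<-z\Phi'(z)$. This means that $W=z^2-|\nabla z|^2$ is nonnegative, vanishes at $x_0$, and is positive outside $U$, which contradicts Lemma \ref{lem:bochner}.

Thus $|\nabla u|\leq hu$ in $X$. The inequality is strict by Lemma \ref{lem:bochner} with $\Phi(z)=z^{-h}$, because it is strict near $M$.
\end{proof}

We can now compare $u$ with the radial solution.

\begin{proposition}\label{prop:grad}
Assume that $q_\sigma\geq1$ on $M$. Then $u=\varphi_\sigma(z)$ for a smooth function $z:X\to[1,\infty)$, and
\begin{align*}
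W:=z^2-1-|\nabla z|^2\geq0,\qquad\Delta z=(n+1)z+A_\sigma(z)W.
\end{align*}
If $q_\sigma\equiv1$, then $rz=1+O_1(r^2)$.
\end{proposition}
\begin{proof}
Let $k$ be the function in Lemma \ref{lem:k} for the parameter $\sigma$. By Lemma \ref{lem:horo}, we can define continuous functions $\zeta\geq1$ and $c>0$ on $X$ by
\begin{align*}
k(\zeta)=\frac{|\nabla u|}u,\qquad c:=\frac u{\varphi_\sigma(\zeta)}.
\end{align*}
By \eqref{phiexp}, $h-k(\zeta)=2\sigma|S_\sigma|\zeta^{-2\sigma}(1+o(1))$ as $\zeta\to\infty$. Comparing with \eqref{bdry}, we see that $(r\zeta)^{-2\sigma}\to q_\sigma$ at $M$. Hence $c$ extends continuously to $\overline X$, with boundary values $q_\sigma^{-h/(2\sigma)}\leq1$.

Let $c_0:=\max\{1,\max_{\overline X}c\}$. Then $0<u/c_0\leq\varphi_\sigma(\zeta)$, so $z:=\varphi_\sigma^{-1}(u/c_0)$ is well defined and $z\geq\zeta$. It is smooth, since $\varphi_\sigma$ is smooth with negative derivative in a neighborhood of $[1,\infty)$. Moreover,
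\begin{align*}
\frac{|\varphi_\sigma'(z)|}{\varphi_\sigma(z)}|\nabla z|=k(\zeta)\leq k(z)=\frac{|\varphi_\sigma'(z)|}{\varphi_\sigma(z)}\sqrt{z^2-1}.
\end{align*}
Thus $W\geq0$, with equality exactly where $c=c_0$. If $c_0>1$, then $W$ vanishes at an interior point and is positive near $M$. This contradicts Lemma \ref{lem:bochner} with $\kappa=1$ and $\Phi=c_0\varphi_\sigma$. Hence $c_0=1$, which proves the first claim.

If $q_\sigma\equiv1$, then \eqref{uexp} and \eqref{phiexp} give $\ln\varphi_\sigma(z)=\ln\varphi_\sigma(1/r)+O_1(r^2)$. For large $z$, the first derivative of $\ln\varphi_\sigma$ with respect to $\ln z$ is close to $-h$ and the second is bounded. Therefore $\ln z=-\ln r+O_1(r^2)$.
\end{proof}

\section{Positivity of the mass}\label{sec:mass}

Throughout this section we assume the hypotheses of Theorem \ref{thm:mass}. For $o\in X$, let $\varrho_o$ be the distance to $o$. By the Laplacian comparison theorem,
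\begin{align*}
\nu_o:=n\coth\varrho_o-\Delta\varrho_o
\end{align*}
is a nonnegative Radon measure on $X\setminus\{o\}$. By \eqref{collar}, $\varrho_o+\ln r$ is bounded near $M$, uniformly for $o$ in a compact set.

\begin{lemma}\label{lem:angle}
For fixed $o\in X$, we have $r\partial_r\varrho_o=-1+O(r^2)$ almost everywhere near $M$.
\end{lemma}
\begin{proof}
Let $b:=-\ln r$. By \eqref{collar}, $|\nabla b|=1$ and $\nabla^2b=(1+O(r^2))(g_+-db^2)$ as quadratic forms. Fix a thin collar $\{r\leq r_1\}$ which does not contain $o$. Consider a minimizing geodesic from $o$ to a point of this collar, and let $\ell$ be the arclength measured from its last entry into the collar. Then $\theta:=db/d\ell$ satisfies
\begin{align*}
\theta(0)\geq0,\qquad\theta'=(1+O(r^2))(1-\theta^2).
\end{align*}
If $r_1$ is small, then $\theta\geq\tanh(\ell/2)$. Hence $r\leq Ce^{-\ell}$ and $\int r^2d\ell\leq C$. Using the equation once more, we get $\theta\geq\tanh(\ell-C)$. Since $\ell\geq\ln(r_1/r)$, this yields $1-\theta\leq Cr^2$. Finally, $\theta=-r\partial_r\varrho_o$ at the endpoint if $\varrho_o$ is differentiable there.
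\end{proof}

\begin{lemma}\label{lem:defect}
Let $(o_j)$ be a sequence which leaves every compact subset of $X$. If $\nu_{o_j}(E)\to0$ for every compact $E\subset X$, then $X=\bH^{n+1}$.
\end{lemma}
\begin{proof}
Fix $x_0\in X$. A subsequence of $\varrho_{o_j}-\varrho_{o_j}(x_0)$ converges locally uniformly to a $1$-Lipschitz function $B$. By assumption $\Delta B=n$ in the sense of distributions, so $B$ is smooth. From each point there starts a limit of minimizing geodesics to $o_j$, along which $B$ decreases at unit speed. Hence $|\nabla B|=1$.

Bochner's formula gives $|\nabla^2B|^2=n$. Since $\nabla^2B$ has trace $n$ and vanishes on $\nabla B$, it follows that $\nabla^2B=g_+-dB^2$. Therefore $X=\R\times\Sigma$ and $g_+=dB^2+e^{2B}g_\Sigma$, with $(\Sigma,g_\Sigma)$ complete. Let $B\to-\infty$. Since the curvature of $X$ is bounded, $\Sigma$ is flat. Since the injectivity radius of $X$ is positive, $\Sigma$ is simply connected. Thus $\Sigma=\R^n$.
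\end{proof}

Next we introduce the singular radial solution. Let
\begin{align*}
N(t):=\sum_{j\geq0}b_j(\cosh t)^{-h-2j},\qquad b_0=1,\qquad4j(j-\gamma)b_j=(h+2j-2)(h+2j-1)b_{j-1}.
\end{align*}
The series converges for $t>0$ and solves \eqref{ode} in the variable $z=\cosh t$. All $b_j$ are positive because $\gamma<1$. Hence $N\geq(\cosh t)^{-h}$ and $N'<0$. Moreover, $N'=-hN(1+O(e^{-2t}))$ as $t\to\infty$. The Wronskian $\sinh^nt\,(N\partial_t\varphi_\gamma-\varphi_\gamma N')$ is constant, and by \eqref{phiexp} its value is $2\gamma|S_\gamma|$. Therefore, using \eqref{phi1},
\begin{align}\label{alpha}
\alpha:=\lim_{t\to0}|\bS^n|\sinh^nt\,|N'(t)|=\frac{2\gamma|S_\gamma||\bS^n|}{\varphi_\gamma(1)},\qquad\frac{2\gamma}{\alpha|d_\gamma|}=2^{-h}c_{n,\gamma}.
\end{align}

\begin{proposition}\label{prop:rep}
Let $f\in C^\infty(M)$ be nonnegative and let $w$ be the extension of $(P_\gamma^g)^{-1}f$. For every $o\in X$ and every compact $E\subset X\setminus\{o\}$,
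\begin{align}\label{rep}
w(o)\geq c_{n,\gamma}\int_Mf(x)\liminf_{r\to0}\big(2r\cosh\varrho_o(x,r)\big)^{-h}dv_g(x)+\frac1\alpha\int_Ew\,|N'(\varrho_o)|\,d\nu_o.
\end{align}
\end{proposition}
\begin{proof}
By (F2), $w\geq0$. The function $v:=N(\varrho_o)$ satisfies
\begin{align*}
\Delta v+\lambda_\gamma v=-\alpha\delta_o+|N'(\varrho_o)|\,\nu_o
\end{align*}
in the sense of distributions. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Let $\chi_\varepsilon:=\chi(r/\varepsilon)$, extended by $1$ outside the collar. Testing with $\chi_\varepsilon w$ for small $\varepsilon$, we obtain
\begin{align}\label{test}
-\alpha w(o)+\int_X\chi_\varepsilon w\,|N'(\varrho_o)|\,d\nu_o=\int_X\langle\nabla\chi_\varepsilon,v\nabla w-w\nabla v\rangle.
\end{align}
By \eqref{ext} and Lemma \ref{lem:angle}, $v$ and $w$ are $O(r^h)$, and
\begin{align*}
r\partial_rv=hv+O(r^{h+2}),\qquad r\partial_rw=hw-\frac{2\gamma}{|d_\gamma|}fr^{n-h}+O(r^{h+2}).
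\end{align*}
Hence the right-hand side of \eqref{test} equals
\begin{align*}
-\frac{2\gamma}{|d_\gamma|}\int_\varepsilon^{2\varepsilon}\frac{\chi'(r/\varepsilon)}{\varepsilon}\int_Mf\,r^{-h}v\,dv_{g_r}\,dr+O(\varepsilon^{2-2\gamma}).
\end{align*}
Now \eqref{rep} follows from $v\geq(\cosh\varrho_o)^{-h}$, Fatou's lemma, and \eqref{alpha}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
For small $\tau>0$, let $o_\tau$ be the point with collar coordinates $(x,r)=(0,\tau)$. Since $X\neq\bH^{n+1}$, Lemma \ref{lem:defect} yields a compact set $E$ and a sequence $\tau_j\to0$ with $\inf_j\nu_{o_{\tau_j}}(E)>0$. Let $f\geq0$ be smooth and supported in a small fixed ball around $p$, and let $w$ be as in Proposition \ref{prop:rep}. The constants below do not depend on $f$ or $j$.

Applying \eqref{rep} at the points of $E$ and dropping the last term, we get $w\geq c\int f\,dx$ on $E$ for some $c>0$. Moreover, $|N'(\varrho_{o_\tau})|\geq c\tau^h$ on $E$. Hence there is $\delta>0$ such that
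\begin{align}\label{delta}
\frac1\alpha\int_Ew\,|N'(\varrho_{o_{\tau_j}})|\,d\nu_{o_{\tau_j}}\geq\delta\,\tau_j^h\int f\,dx.
\end{align}

To estimate the first term in \eqref{rep}, join $(0,\tau)$ to $(x,r)$ by a geodesic of the hyperbolic metric $r^{-2}(dr^2+|dx|^2)$. Its hyperbolic length $\ell$ satisfies $2\tau r\cosh\ell=|x|^2+\tau^2+r^2$. Its height is at most $|x|+\tau+r$, and the integral of the $n$-th power of the height with respect to hyperbolic arclength is at most $C(|x|+\tau+r)^n$. Since $g_r=|dx|^2+O(r^n)$ near $p$, it follows that $\varrho_{o_\tau}(x,r)\leq\ell+C(|x|+\tau+r)^n$. Therefore
\begin{align}\label{dist}
\liminf_{r\to0}\big(2r\cosh\varrho_{o_\tau}(x,r)\big)^{-h}\geq\tau^h(|x|^2+\tau^2)^{-h}e^{-C(|x|+\tau)^n}.
\end{align}
We insert \eqref{delta} and \eqref{dist} into \eqref{rep}, divide by $\tau_j^h$, and let $j\to\infty$. Since $\tau^{-h}w(o_\tau)\to(P_\gamma^g)^{-1}f(p)$, we obtain
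\begin{align*}
\int G(p,x)f(x)\,dx\geq\int\left(c_{n,\gamma}|x|^{2\gamma-n}e^{-C|x|^n}+\delta\right)f(x)\,dx.
\end{align*}
The function $G(p,\cdot)$ is smooth away from $p$ and $f$ is arbitrary. Thus
\begin{align*}
G(p,x)\geq c_{n,\gamma}|x|^{2\gamma-n}+\delta-C|x|^{2\gamma}
\end{align*}
for small $x\neq0$, as required.
\end{proof}

\section{Dependence on the order}\label{sec:order}

In this section $n\geq3$ and $Y_1(M)\geq0$, so that $\lambda_0(X)=\frac{n^2}4$ by (F3). We keep the metric fixed and let the order vary.

\begin{proposition}\label{prop:id}
Assume that one of the following holds:
\begin{enumerate}
\item[(a)] $\sigma\in(0,1)$, $q_\sigma\equiv1$, and $z$ is given by Proposition \ref{prop:grad};
\item[(b)] $\sigma=\frac n2+1$, $R_g\equiv n(n-1)$, and $z=V$.
\end{enumerate}
Then $W:=z^2-1-|\nabla z|^2\geq0$, and $W>0$ unless $X=\bH^{n+1}$. For every $\gamma\in(0,1)$,
\begin{align}\label{id}
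\bar q_\gamma-1=\frac{\sigma^2-\gamma^2}{2\gamma|S_\gamma|\Vol(M,g)}\int_Xu_\gamma\,K_{\gamma,\sigma}(z)\,W.
\end{align}
Moreover, $u_\gamma\leq\varphi_\gamma(z)$ if $\gamma\leq\sigma$, and $u_\gamma\geq\varphi_\gamma(z)$ if $\gamma\geq\sigma$.
\end{proposition}
\begin{proof}
In case (b), $W$ is superharmonic with zero boundary values by (F3), so $W\geq0$ and $z\geq1$. In both cases, therefore,
\begin{align*}
z\geq1,\qquad W\geq0,\qquad\Delta z=(n+1)z+A_\sigma(z)W,\qquad rz=1+O_1(r^2).
\end{align*}
Since $z$ attains its minimum, Lemma \ref{lem:bochner} shows that $W>0$ unless $X=\bH^{n+1}$.

Let $v:=\varphi_\gamma(z)$. By \eqref{ode} and \eqref{wr},
\begin{align*}
D_\gamma v&=-\varphi_\gamma''\,(z^2-1-W)-\varphi_\gamma'\,\big((n+1)z+A_\sigma W\big)-\lambda_\gamma\varphi_\gamma\\
&=|\varphi_\gamma'|(A_\sigma-A_\gamma)W=(\sigma^2-\gamma^2)K_{\gamma,\sigma}(z)W.
\end{align*}
By \eqref{phiexp}, $v=r^{h_\gamma}(1+S_\gamma r^{2\gamma}+O_1(r^2))$. The remaining claims follow from Lemma \ref{lem:green} with $\beta=S_\gamma<0$.
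\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mon}]
If $X=\bH^{n+1}$, then $\cY\equiv1$ on $(0,1]$ by definition. Hence $\cY_0(g)\geq1$ for all $g$, with equality for the round metric, and $\cY(0)=1$. From now on, let $X\neq\bH^{n+1}$.

Let $\sigma\in(0,1)$. By Lemma \ref{lem:zero} and (F4), $0<\cY(\sigma)<1$. By (F2), there is a minimizing metric $g$, which we scale so that $q_\sigma\equiv1$. Then $\cY(\sigma)=(\Vol(M,g)/|\bS^n|)^{2/n}$. Since $Y_\gamma(M)\geq0$ for $\gamma\in(0,1]$, we have $\bar q_\gamma\geq0$ and
\begin{align}\label{frozen}
\cY(\gamma)\leq\cY_\gamma(g)=\bar q_\gamma^{\,1/\gamma}\,\cY(\sigma)\qquad\text{for all }\gamma\in(0,1].
\end{align}
By \eqref{id}, $\bar q_\gamma<1$ for $\gamma\in(\sigma,1)$, and $\bar q_1\leq1$ by continuity. Hence $\cY(\gamma)<\cY(\sigma)$ for $\gamma\in(\sigma,1)$, and $\cY(1)\leq\cY(\sigma)$. Since $\sigma\in(0,1)$ is arbitrary, $\cY$ is strictly decreasing on $(0,1]$.

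For any metric $\hat g$ in the conformal class,
\begin{align*}
\cY_0(\hat g)=\lim_{\gamma\to0^+}\cY_\gamma(\hat g)\geq\lim_{\gamma\to0^+}\cY(\gamma).
\end{align*}
By Lemma \ref{lem:zero}, the strict monotonicity therefore extends to $[0,1]$.

It remains to prove the upper bound in \eqref{rate}. Let $\sigma\leq\frac14$ and let $g$ be as above. Since $\bar q_{1/2}\geq0$ and $u_{1/2}\geq\varphi_{1/2}(z)$, formula \eqref{id} with $\gamma=\frac12$ gives
\begin{align*}
\int_X\varphi_{1/2}(z)K_{1/2,\sigma}(z)W\leq\frac{16}3|S_{1/2}|\Vol(M,g).
\end{align*}
For $0<\gamma<\sigma$ we have $u_\gamma\leq\varphi_\gamma(z)$, and $|S_\gamma|$ is bounded below by a positive constant depending only on $n$. Thus \eqref{id} and \eqref{Kbd} yield
\begin{align*}
\bar q_\gamma\leq1+C\sigma^2\gamma,\qquad C=C(n).
\end{align*}
Letting $\gamma\to0^+$ in the equality in \eqref{frozen}, we conclude that $\cY(0)\leq\cY_0(g)\leq e^{C\sigma^2}\cY(\sigma)$.
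\end{proof}

Formula \eqref{id} is restricted to $\gamma<1$. However, $\bar q_\gamma$ is analytic across $\gamma=1$, so the first order term at this point also controls slightly larger orders.

\begin{lemma}\label{lem:one}
If $X\neq\bH^{n+1}$ and $R_g\equiv n(n-1)$, then $\bar q_1=1$ and $\partial_\gamma\bar q_\gamma|_{\gamma=1}<0$.
\end{lemma}
\begin{proof}
We have $P_1^g1=\frac{n-2}{4(n-1)}R_g=\Lambda_1$, so $\bar q_1=1$. As $\gamma\to1^-$, we have $(1-\gamma)|S_\gamma|\to\Lambda_1/4$, and $u_\gamma$ converges pointwise to a function $u_1\geq0$ which is positive near $M$. We divide \eqref{id} in case (b) by $1-\gamma$. Fatou's lemma then gives, with $\sigma=\frac n2+1$,
\[
-\partial_\gamma\bar q_\gamma|_{\gamma=1}\geq\frac{2(\sigma^2-1)}{\Lambda_1\Vol(M,g)}\int_Xu_1K_{1,\sigma}(V)W>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $n=2m+1\geq5$ and fix an integer $k>m+1$. We fill the round lens space $M=\bS^n/\mathbb Z_k$ with a metric from the family of Page and Pope \cite{PP}.

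Write the round metric as $g=\eta^2+g_{FS}$. Here $g_{FS}$ is the Fubini--Study metric on $\mathbb{CP}^m$ with Einstein constant $2(m+1)$, and $\eta$ is the connection form of the Hopf fibration, whose fibers in $M$ have length $2\pi/k$. Since $2k>n+1$, there is $\xi_0>1$ with $n\xi_0+\xi_0^{-1}=2k$. On $(\xi_0,\infty)\times M$, let
\begin{align*}
g_+:=\frac{d\xi^2}{F}+F\eta^2+(\xi^2-1)g_{FS},\qquad F(\xi):=\xi^2-1-\frac{\mu\,\xi}{(\xi^2-1)^m},\qquad\mu:=\frac{(\xi_0^2-1)^{m+1}}{\xi_0}.
\end{align*}
The eigenvalues of the Ricci tensor are
\begin{align*}
-\frac{F''}2-\frac{m\xi F'}{\xi^2-1}+\frac{2mF}{(\xi^2-1)^2}\qquad\text{and}\qquad\frac{2(m+1)-\xi F'}{\xi^2-1}-\frac{((2m-1)\xi^2+1)F}{(\xi^2-1)^2},
\end{align*}
the first in the radial and fiber directions and the second in the horizontal ones. Both equal $-n$.

The function $(\xi^2-1)^{m+1}/\xi$ is increasing, so $F>0$ for $\xi>\xi_0$. Moreover, $F(\xi_0)=0$ and $F'(\xi_0)=n\xi_0+\xi_0^{-1}=2k$. Hence the fibers collapse at $\xi=\xi_0$ with angle $2\pi$, and $g_+$ extends smoothly to a complex line bundle $X$ over $\mathbb{CP}^m$. The metric $\xi^{-2}g_+$ is smooth up to the boundary in the coordinate $1/\xi$ and restricts to $g$ there. Thus $X$ is Poincar\'e--Einstein, and it is not $\bH^{n+1}$ because $M$ is not a sphere.

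Let $j\in\{1,2\}$. The operator $P_j$ is local, so lifting a conformal metric from $M$ to $\bS^n$ preserves $\bar q_j$ and multiplies the volume by $k$. By the sharp Sobolev inequality on the sphere \cite{B}, $\cY_j(\hat g)\geq k^{-2/n}$ for every conformal metric $\hat g$ on $M$, with equality for $g$. Hence
\begin{align*}
\cY(1)=\cY(2)=k^{-2/n}.
\end{align*}
By Lemma \ref{lem:one}, there is $\varepsilon>0$ such that the metric $g$ satisfies $0<\bar q_\gamma<1$ for $\gamma\in(1,1+\varepsilon)$. For these $\gamma$, we have $\cY(\gamma)\leq\cY_\gamma(g)<k^{-2/n}$.
\end{proof}

\section{Closing remarks}\label{sec:rmk}

\begin{remark}[On pointwise comparisons]
In case (a) of Proposition \ref{prop:id}, the inequalities between $u_\gamma$ and $\varphi_\gamma(z)$ can be read at the boundary. They give $q_\gamma\geq1$ for $\gamma\in(0,\sigma)$ and $q_\gamma\leq1$ for $\gamma\in(\sigma,1)$, at every point of $M$. Differentiating in the order, we obtain
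\begin{align*}
P^g_\sigma1\equiv\Lambda_\sigma\qquad\Longrightarrow\qquad\partial_\gamma P^g_\gamma|_{\gamma=\sigma}1\leq\partial_\gamma\Lambda_\gamma|_{\gamma=\sigma}\quad\text{on }M.
\end{align*}
This is a sharp bound for the logarithmic operator attached to each intermediate order.
\end{remark}

\begin{remark}[On the range of monotonicity]
For odd $n\geq5$, let $\gamma_*(n)$ be the supremum of all $\gamma<\frac n2$ such that $\cY$ is nonincreasing on $[0,\gamma]$ for every Poincar\'e--Einstein manifold with $Y_1(M)\geq0$. Our theorems show that $1\leq\gamma_*(n)\leq2$ and that monotonicity fails on $[0,2]$. We do not determine $\gamma_*(n)$, and we give no counterexample for $n=3$ or for even $n$.
\end{remark}

\begin{remark}[On boundary regularity]
We have assumed a smooth compactification, as in \cite{GZ,GoQ}. By \cite{CDLS}, a $C^2$ conformally compact Einstein metric with smooth conformal infinity has one if $n=2$, if $n$ is odd, or if the Fefferman--Graham obstruction tensor vanishes. This includes all locally conformally flat conformal infinities. In the remaining cases, logarithmic terms appear in $g_r$ from order $r^n$ on. Our arguments use the regularity at $M$ only through the facts listed in Section \ref{sec:def}, so they apply to such metrics whenever those facts hold.
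\end{remark}

\end{document}
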